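\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Sharp incidence bounds for light rays and tangent circles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $m$ light rays and $n$ points in $\R^3$ have $O_\eps((m^{1/2}n^{2/3}+m+n)^{1+\eps})$ incidences, with no spacing hypothesis. The same bound holds for tangencies between $m$ directed points and $n$ circles in the plane. Apart from the $\eps$, the exponents are optimal. They improve on the bound $O(m^{3/5}n^{3/5}+m+n)$ and agree with the endpoint exponents of the restricted X-ray transform.
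\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the number of incidences between finitely many points and finitely many light rays in $\R^3$. The corresponding problem for Lebesgue measure is well understood. If $X$ is the X-ray transform restricted to lines with directions $(1,t,t^2)$, then
\begin{equation}\label{E:Xray}
\langle X\chi_G,\chi_H\rangle\lesssim |G|^{2/3}|H|^{1/2}
\end{equation}
for every set $G$ of points and every set $H$ of such lines; see \cite{DS} and the references there. By the theory of Tao and Wright \cite{TW}, exponents of this kind are dictated by the volumes of Carnot--Carath\'eodory balls. For the Radon transform in the plane both exponents equal $2/3$, and the Szemer\'edi--Trotter theorem \cite{ST} says that they persist when Lebesgue measure is replaced by counting measure.

We ask whether the exponents in \eqref{E:Xray} persist as well. The underlying geometry is one step deeper than that of points and lines in the plane, since brackets of length three are needed to span the tangent space.

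The question has mostly been studied in terms of circles. The circles tangent to a given line at a given point (a \emph{directed point}) form a pair of light rays in the space of centres and radii. Wolff \cite{Wolff} showed that $n$ circles, no three tangent at one point, have $O(n^{3/2+\eps})$ tangencies. Ellenberg, Solymosi and Zahl \cite{ESZ} obtained the bound $O(n^{3/2})$ for the number of directed points of tangency. For $m$ directed points and $n$ circles, the best incidence bound known to us is
\begin{equation}\label{E:SSZ}
O(m^{3/5}n^{3/5}+m+n),
\end{equation}
due to Sharir, Solomon and Zlydenko \cite{SSZ}. Lattice examples give only $m^{1/2}n^{2/3}$. Maldague and Ortiz \cite{MO} have gone below the exponent $3/2$ by Fourier analysis, but their circles are required to be well spaced.

We show that the lattice examples are extremal among all finite configurations, up to an arbitrarily small power. The starting point is the device by which Dendrinos and Stovall \cite{DS} proved \eqref{E:Xray} and its analogues for degenerate curves: parameters are cut at quantiles and placed in order, so that the ways in which they cluster never have to be classified.

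\section{Results and methods}

A \emph{parabola} is a real polynomial $x(s)$ of degree at most two. We write $\dot x$ for its derivative and call the constant $w_x=\ddot x$ its \emph{curvature}. A \emph{jet} is a point $p=(t,v,z)\in\R^3$, and $p$ is \emph{incident} to $x$ if
\[
x(t)=z,\qquad \dot x(t)=v.
\]
Parabolas form a copy of $\R^3$, in which the parabolas incident to $p$ make up a line with direction $(s-t)^2$. These lines are the light rays.

\begin{theorem}\label{T:main}
For each $\eps>0$ there is a constant $C_\eps$ such that the number $I$ of incidences between any $m$ jets and any $n$ parabolas satisfies
\begin{equation}\label{E:main}
I\le C_\eps\,(m^{1/2}n^{2/3}+m+n)^{1+\eps}.
\end{equation}
\end{theorem}

\begin{corollary}\label{C:circles}
The bound \eqref{E:main} holds for the number of tangencies between $m$ directed points and $n$ circles in the plane. If $k\ge \max\{2,n^\eps\}$, the number of directed points at which at least $k$ of the circles are tangent is
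\[
O_\eps\bigl(n^{4/3+\eps}k^{-2}+n^{1+\eps}k^{-1}\bigr).
\]
\end{corollary}

Up to the $\eps$, this improves \eqref{E:SSZ} throughout the range $n^{2/3}<m<n^{3/2}$ in which \eqref{E:SSZ} is not linear. The second bound should be compared with $n^{3/2}k^{-5/2}+nk^{-1}$, which follows from \eqref{E:SSZ}. The restriction on $k$ is needed in our proof, and we do not improve Wolff's exponent for $k=2$.

The exponents cannot be lowered. Take the parabolas $x_0+x_1s+x_2s^2$ and the jets $(t,v,z)$ with nonnegative integer entries satisfying
\[
x_0<A^2B,\quad x_1<AB,\quad x_2<B;\qquad t<A,\quad v<3AB,\quad z<3A^2B.
\]
Then $n=A^3B^3$, $m=9A^4B^2$, and $I=A^4B^3=\frac13m^{1/2}n^{2/3}$.

\subsection{Cells and ordering}
Suppose that each parabola has $A$ jets and each jet has $B$ parabolas. Roughly speaking, we must show that $I\gtrsim A^4B^3$. The factor $B^3$ will come from the joints theorem. For the factor $A^4$, we sort the jets into cells of shape $\ell\times\ell\times\ell^2$. We prove that if these cut each parabola into $r$ pieces, then nearly $r^4$ cells are occupied.

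The obstacle is that a finite set may cluster at unrelated scales in different places, so that no single value of $\ell$ is useful and there are too many values to pigeonhole. In Christ's method of refinements \cite{Christ}, clustering is handled by the band structure argument. In \cite{DS}, following a suggestion of Gressman, that argument is replaced by quantiles and ordering, and we do the same. The $t$-axis is cut by rank, so $\ell$ varies from cell to cell. When several parameters or scales compete, we order them and work from an extreme one; see Lemmas~\ref{L:curv}, \ref{L:lac} and~\ref{L:frame}. Cutting by rank is also central to the recent work of Cushman, Demeter and Wu \cite{CDW} on additive energy.

\subsection{Two regimes}
If all curvatures lay very close to two fixed values, the problem would reduce to points and lines in the plane (compare \cite{FOP}). Two hairbrush arguments in the manner of \cite{Wolff} would then give $r^4$ cells. Localizing the curvatures has a cost, but curvature is invariant under the dilations that preserve the shape of the cells. The cost is therefore paid once and the benefit is reused at many scales, as in Pramanik and Seeger \cite{PS} and Guth \cite{Guth}.

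This fails if the scales $\ell$ decrease doubly exponentially. In that case we show that every scale produces a new large family of nearby parabolas, and that there is not enough room for all of them.

Section~\ref{S:red} reduces the theorem to a count of cells, and Section~\ref{S:cells} carries out the count. The construction of the cells is deferred to Section~\ref{S:constr}.

\subsection*{Notation}
We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$, with $C$ independent of the parameter $N$ introduced below. We write $A\sim B$ if $A\lesssim B\lesssim A$. Primes never denote derivatives.

\section{Reduction to a count of cells}\label{S:red}

We will argue by contradiction along a sequence of configurations indexed by $N\to\infty$. We pass to subsequences without comment and always take $N$ large.

\subsection*{Dimension}
The following bookkeeping is standard; compare \cite{ANSTV,BB}. Fix a \emph{unit} $R=N^\rho$ with $\rho>0$, and let $\Omega$ be a nonempty set with at most $N^{O(1)}$ elements. A subset is \emph{large} if it has at least $N^{-o(1)}|\Omega|$ elements. A \emph{variable} is a function on $\Omega$, and its \emph{fibres} are its nonempty level sets.

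A finite family of variables is \emph{regular} if, for every tuple $f$ of its members, the fibres of $f$ have the same size up to a factor $N^{o(1)}$ and
\[
|f(\Omega)|=R^{\dim f+o(1)}
\]
for some constant $\dim f$.

\begin{lemma}\label{L:reg}
Every finite family of variables is regular on some large subset. If a variable is regular both on $\Omega$ and on a large subset, its dimension is the same on both.
\end{lemma}

The proof is in Section~\ref{S:constr}. Whenever we introduce new variables, or pigeonhole among $N^{o(1)}$ alternatives, we replace $\Omega$ by a large subset on which all variables so far introduced are regular. This happens boundedly often and changes no dimension computed earlier.

Put $\dim(f\mid g)=\dim(f,g)-\dim g$. Each fibre of $g$ splits into $R^{\dim(f\mid g)+o(1)}$ nearly equal fibres of $(f,g)$. This has the following consequences.
\begin{itemize}
\item We have $\dim(f\mid g,h)\le\dim(f\mid g)$.
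\item We have $\dim(f\mid g)=0$ exactly when $f$ takes $N^{o(1)}$ values on each fibre of $g$. We then say that $g$ \emph{determines} $f$.
\item If $\dim(f\mid g)>0$, every element has a partner with the same $g$ and a different $f$. Moreover, any set on which $f$ is a function of $g$ has $o(|\Omega|)$ elements.
\item Restricting to one fibre of $g$ replaces $\dim f$ by $\dim(f\mid g)$.
\end{itemize}

\subsection*{Ordered systems}
Let $\Lambda=\log N$.

\begin{definition}
An \emph{ordered system of depth $L$} is a set $\Omega$ of triples $\omega=(x,p,y)$, together with variables $T_0,\dots,T_L$, having the following properties. The jet $p=(t,v,z)$ is incident to both parabolas $x$ and $y$, and
\begin{equation}\label{E:trans}
|w_x|\le1,\qquad |w_y|\le 1,\qquad |w_x-w_y|\ge\tfrac12.
\end{equation}
Each $T_k$ is a closed interval of length $\ell_k>0$, distinct values of $T_k$ are disjoint, and $T_0\supset\dots\supset T_L\ni t$. Finally,
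\begin{equation}\label{E:whit}
\dist(T_{k+1},\partial T_k)\ge\Lambda\ell_{k+1},\qquad 0\le k<L.
\end{equation}
The system is \emph{balanced} if $\dim(T_k\mid x,T_0)=\dim(T_k\mid y,T_0)=k$ for all $k$.
\end{definition}

The lengths $\ell_k$ depend on $\omega$. Quantities belonging to $\omega'$ will carry a prime. By \eqref{E:whit},
\begin{equation}\label{E:sep}
T_k\ne T_k'\quad\Longrightarrow\quad |t-t'|\ge\Lambda\max\{\ell_{k+1},\ell_{k+1}'\}.
\end{equation}

If $c_k$ is the left endpoint of $T_k$, the \emph{cell} of level $k$ is the variable
\[
Q_k=\Bigl(T_k,\ \Bigl\lfloor\frac v{\ell_k}\Bigr\rfloor,\ \Bigl\lfloor\frac{z-v(t-c_k)}{\ell_k^2}\Bigr\rfloor\Bigr).
\]
We will use only the following three properties.
\begin{itemize}
\item[(C1)] $Q_k$ determines $T_k$, and each of $(x,T_k)$ and $(y,T_k)$ determines $Q_k$.
\item[(C2)] If $Q_k=Q_k'$, then $|t-t'|+|v-v'|\lesssim\ell_k$ and $|z'-z-v(t'-t)|\lesssim\ell_k^2$.
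\item[(C3)] $Q_k$ determines $Q_j$ for $j\le k$.
\end{itemize}
Indeed, $v=\dot x(c_k)+O(\ell_k)$ and $z-v(t-c_k)=x(c_k)+O(\ell_k^2)$, which gives (C1). Property (C2) is immediate from the definition and implies (C3).

Suppose that $Q_0$ is constant, and let $x_*$ be the first entry of some triple. For $|\lambda|\sim1$, we may apply the map
\begin{equation}\label{E:rescale}
x(s)\longmapsto \lambda^{-1}\ell_0^{-2}(x-x_*)(c_0+\ell_0s)
\end{equation}
to all parabolas, and the induced map to all jets. This preserves incidences, ratios of lengths, and (C1)--(C3), and it preserves \eqref{E:trans} up to constants. Afterwards $T_0=[0,1]$ and $|v|,|z|\lesssim1$.

Our main estimate is the following.

\begin{proposition}\label{P:cells}
For every $\kappa<4$ there is an integer $L\ge2$ such that every balanced ordered system of depth $L$ satisfies $\dim(Q_{k+1}\mid Q_k)>\kappa$ for some $k<L$.
\end{proposition}

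\subsection*{A minimal counterexample}
Suppose that \eqref{E:main} fails for some $\eps$, and write $\Phi(m,n)=m^{1/2}n^{2/3}+m+n$. Then there are configurations with $I/\Phi^{1+\eps}\to\infty$. We may assume that none of them has a subconfiguration with a larger ratio.

Put $N=\Phi(m,n)$, let $U$ be the set of incidences $(p,x)$, and make $p$ and $x$ regular. With the unit $R=N$, the number $\dim(p,x)$ exceeds each of $\dim p$, $\dim x$ and $\frac12\dim p+\frac23\dim x$ by at least $\eps$. Hence $\dim(p\mid x)$ and $\dim(x\mid p)$ are positive, and for some $0<\gamma<1$,
\begin{equation}\label{E:counter}
\dim(p,x)\le(4-2\gamma)\dim(p\mid x)+3\dim(x\mid p).
\end{equation}
These conclusions do not depend on the unit.

\begin{proposition}\label{P:constr}
Let $M\ge1$ be an integer, and choose the unit so that $\dim(p\mid x)=M+1$. Then there is a balanced ordered system of depth $M$, with $T_0$ constant, on which $p$, $x$ and $(p,x)$ have the same dimensions as on $U$.
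\end{proposition}

Granting the two propositions, we can prove the theorem.

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $\kappa=4-\gamma/2$ and take $L$ from Proposition~\ref{P:cells}. Choose an integer $r\ge 8L/\gamma$ and apply Proposition~\ref{P:constr} with $M=L^r$.

Restrict for a moment to a fibre of $Q_M$, and put $d=\dim(p,x)-\dim Q_M$. By (C1), $\dim(p\mid x,Q_M)=1$. Thus $x$ has dimension $d-1$ on the fibre, and $p$ has dimension $d-\dim(x\mid p)$. Each parabola in the fibre lies on at least three of its light rays. These rays have distinct values of $t$, so their directions $(s-t)^2$ are linearly independent.

The joints theorem of Guth and Katz \cite{GK} states that, given $K$ lines in $\R^3$, only $O(K^{3/2})$ points lie on three of them with independent directions. Therefore $d-1\le\frac32(d-\dim(x\mid p))$, that is, $d\ge3\dim(x\mid p)-2$. By \eqref{E:counter}, and since $M\ge6/\gamma$,
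\[
\dim Q_M\le(4-2\gamma)(M+1)+2\le(4-\gamma)M.
\]

By (C3), the sequence $\dim Q_k$ is nondecreasing. Cut $[0,M]$ into $L^j$ equal intervals, and let $\theta_j$ be the least average slope of this sequence on one of them. Then $4-\gamma\ge\theta_0\ge\dots\ge\theta_r\ge0$, so $\theta_j-\theta_{j+1}\le4/r$ for some $j<r$.

Consider an interval attaining $\theta_j$. Its $L$ subintervals have slopes at least $\theta_j-4/r$, with mean $\theta_j$. Each slope is therefore at most $\theta_j+4L/r\le\kappa$. Keep only the levels at the endpoints of these subintervals, and replace $R$ by $R^{M/L^{j+1}}$. The result is a balanced system of depth $L$ which contradicts Proposition~\ref{P:cells}.
\end{proof}

\section{Lower bounds for the number of cells}\label{S:cells}

Proposition~\ref{P:cells} follows from three lemmas. The first bounds the cost of localizing the curvature, and the other two treat the two regimes.

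\begin{lemma}\label{L:curv}
Consider a balanced system with $\dim(Q_{i+1}\mid Q_i)\le4$ for all $i$. Let $j+2\le k$ and $\eta=\ell_k/\ell_{j+2}$. Then
\[
\dim(\lfloor w_x/\eta\rfloor\mid Q_k)\le4(k-j),
\]
and the same holds for $w_y$.
\end{lemma}

\begin{lemma}\label{L:planar}
Consider an ordered system of depth $J\ge10$ with $Q_0$ constant. Assume that each of $w_x$ and $w_y$ stays in an interval of length $\eta$, where $\eta\le(\ell_J/\ell_0)^3$ for every triple. Assume also that $\dim(T_k\mid x)$ and $\dim(T_k\mid y)$ lie in $[k-\frac12,k]$ for all $k$. Then $\dim Q_J\ge4J-26$.
\end{lemma}

\begin{lemma}\label{L:lac}
Let $c\ge8$ be an integer. There is no balanced system of depth $82c$, with $Q_0$ constant and $\dim(Q_{k+1}\mid Q_k)\le4$ for all $k$, in which every triple satisfies
\[
\ell_{(i+1)c}/\ell_0\le(\ell_{ic}/\ell_0)^{10},\qquad 1\le i\le81.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{P:cells} from the lemmas]
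Choose $J\ge10$ with $4J-26>\kappa J$, and put
\[
A=60J,\qquad B=128J,\qquad c=AB,\qquad L=2+82c.
\]
Suppose that $\dim(Q_{k+1}\mid Q_k)\le\kappa$ for all $k<L$. Let $k_i=2+ic$ and $\Theta_i=\log(\ell_{k_i}/\ell_{k_{i+1}})$ for $0\le i\le81$.

If $\Theta_{i+1}>10\Theta_i$ for all $i\le 80$ on a large set, then $\Theta_i\ge9(\Theta_0+\dots+\Theta_{i-1})$ there. Restricting to a fibre of $Q_2$ and renumbering the levels, we contradict Lemma~\ref{L:lac}. We may therefore fix $i$ with $\Theta_{i+1}\le10\Theta_i$ on $\Omega$.

Cut $[k_i,k_{i+1}]$ into $B$ intervals of length $A$. By pigeonholing, one of them, say $[j,j+A]$, satisfies
\[
\eta:=\ell_{j+A}/\ell_j\le e^{-\Theta_i/B}
\]
on $\Omega$. Let $D=(\lfloor w_x/\eta\rfloor,\lfloor w_y/\eta\rfloor)$. Lemma~\ref{L:curv} gives $\dim(D\mid Q_{j+A})\le8(A+2)\le16A$. Hence
\[
\phi(k):=\dim(D\mid x,T_k)+\dim(D\mid y,T_k)
\]
is at most $32A$ for $k\ge k_{i+1}$. Both summands are nonincreasing in $k$.

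Next cut $[k_{i+1},k_{i+2}]$ into $c/J$ intervals $[k,k+J]$. For each triple, at least half of these intervals satisfy
\[
\log(\ell_k/\ell_{k+J})\le 2J\Theta_{i+1}/c\le\Theta_i/(3B).
\]
We may assume that it is the same half for all triples. On one interval in this half,
\[
\phi(k)-\phi(k+J)\le64AJ/c=\tfrac12.
\]
For $0\le q\le J$, property (C1) and the definition of conditional dimension give
\[
\dim(T_{k+q}\mid x,Q_k,D)=q-\bigl[\dim(D\mid x,T_k)-\dim(D\mid x,T_{k+q})\bigr]\in[q-\tfrac12,q].
\]
The same holds for $y$. On a fibre of $(Q_k,D)$, the number $\eta$ is constant and $\eta\le(\ell_{k+J}/\ell_k)^3$. Lemma~\ref{L:planar} therefore applies to the levels $k,\dots,k+J$, and
\[
4J-26\le\dim(Q_{k+J}\mid Q_k,D)\le\dim(Q_{k+J}\mid Q_k)\le\kappa J.
\]
This contradicts the choice of $J$.
\end{proof}

We turn to the lemmas.

\begin{proof}[Proof of Lemma~\ref{L:curv}]
Order the triples by the value of $\eta$. Let $G$ consist of those $\omega$ for which there is an $\omega'$ with the same $(x,Q_j)$, a different $T_{j+1}$, and $\eta'\le\eta$. Outside $G$, the variable $T_{j+1}$ is a function of $(x,Q_j)$. Since $\dim(T_{j+1}\mid x,Q_j)=1$, the set $G$ is large.

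For $\omega\in G$ we have $w_x=(v-v')/(t-t')$. By (C2) and \eqref{E:sep}, the pair $(Q_k,Q_k')$ confines $w_x$ to an interval of length
\[
O\Bigl(\frac{\ell_k+\ell_k'}{\max\{\ell_{j+2},\ell_{j+2}'\}}\Bigr)=O(\eta+\eta')=O(\eta).
\]
By (C3), once $Q_k$ is fixed there are at most $R^{\dim(Q_k\mid Q_j)+o(1)}\le R^{4(k-j)+o(1)}$ possibilities for $Q_k'$. This proves the bound for $w_x$, and the argument for $w_y$ is identical.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:planar}]
Fix a triple $(x_*,p_*,y_*)$ and apply \eqref{E:rescale} with $\lambda=w_{y_*}-w_{x_*}$. Then $w_x=O(\eta)$, $w_y=1+O(\eta)$ and $\eta\le\ell_J^3$. Define
\[
\tau=t-v,\qquad \zeta=z-\tfrac12v^2,\qquad \xi=z-vt+\tfrac12v^2,
\]
so that $\zeta=\xi+v\tau$. Differentiating along a parabola shows the following.
\begin{itemize}
\item For triples with the same $x$, the pair $(v,\xi)$ varies by $O(\eta)$, and $|\tau-\tau'|\sim|t-t'|$.
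\item For triples with the same $y$, the pair $(\tau,\zeta)$ varies by $O(\eta)$, and $|v-v'|\sim|t-t'|$.
\end{itemize}
Thus $y$ behaves like the point $(\tau,\zeta)$, and $x$ like the line with slope $v$ and intercept $\xi$. For each $x$ fix one of its pairs $(v_x,\xi_x)$, and for each $y$ fix one of its pairs $(\tau_y,\zeta_y)$.

The height of the point of $\omega'$ above the line of $\omega$ is
\begin{align*}
\Delta(\omega,\omega')&=\zeta'-\xi-v\tau'=(\zeta'-\zeta)-v(\tau'-\tau)\\
&=z'-z-v(t'-t)-\tfrac12(v'-v)^2.
\end{align*}
By (C2), $\Delta(\omega,\omega')=O(\ell_k^2)$ if $Q_k=Q_k'$.

\emph{Step 1: a width determined by $y$.}
Let $\mu(s,\rho)$ be the number of triples in the present $\Omega$ with $|\tau-s|\le\rho$. Call $\omega$ bad if $\mu(\tau,\ell_{J-6})<2\mu(\tau,\ell_{J-3})$.

Suppose that $\omega$ and $\omega'$ have the same $(x,T_{J-5})$ and different $T_{J-4}$. By \eqref{E:sep} and \eqref{E:whit}, the intervals $[\tau-\ell_{J-3},\tau+\ell_{J-3}]$ and $[\tau'-\ell_{J-3}',\tau'+\ell_{J-3}']$ are disjoint. Both lie within $\ell_{J-6}$ of $\tau$ and of $\tau'$. The triple whose interval has the smaller count is then not bad. Since $\dim(T_{J-4}\mid x,T_{J-5})\ge\frac12$, there are only $o(|\Omega|)$ bad triples.

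Let $h_q(s)$ be the least $\rho$ with $\mu(s,\rho)\ge2^q$. This is a $1$-Lipschitz function of $s$. Every triple that is not bad satisfies
\[
\ell_{J-3}<h_q(\tau)\le\ell_{J-6}
\]
for some integer $0\le q\lesssim\log N$, and we may assume that $q$ is constant. Let $h$ be the least power of two with $h\ge h_q(\tau)$. On a fibre of $y$ or of $Q_{J-2}$, the variation of $\tau$ is $o(\ell_{J-3})$. Hence $h$ is constant up to a bounded factor on each such fibre.

\emph{Step 2: tubes.}
Put $\bar\tau=h\lfloor\tau/h\rfloor$ and $\bar v=c_2-\bar\tau$, where $c_2$ is the left endpoint of $T_2$. Then $|v-\bar v|\lesssim\ell_2$. Define
\[
S=\Bigl(T_2,\ h,\ \bar\tau,\ \Bigl\lfloor\frac{\zeta-\bar v(\tau-\bar\tau)}{h\ell_2}\Bigr\rfloor\Bigr).
\]
For two triples with the same first three entries of $S$, the numerators in the last entry differ by
\[
\Delta(\omega,\omega')+(v-\bar v)(\tau'-\tau)=\Delta(\omega,\omega')+O(h\ell_2).
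\]
Together with Step 1 and the bound $\eta\le\ell_J^3$, this gives the following.
\begin{itemize}
\item[(S1)] If $S=S'$, then $|v-v'|\lesssim\ell_2$ and $|\Delta(\omega,\omega')|\lesssim h\ell_2$.
\item[(S2)] Each of $(y,T_2)$ and $Q_{J-2}$ determines $S$.
\item[(S3)] The pair $(x,S)$ determines $T_{J-7}$.
\end{itemize}
For (S3), note that triples with the same $(x,S)$ have $|t-t'|\lesssim h\lesssim\ell_{J-6}$, and use \eqref{E:sep}.

\emph{Step 3: the number of tubes.}
Fix $x$, and choose one triple $\omega$ containing it for each possible value of $T_{J-7}$. For each such $\omega$, choose $\omega''$ with the same $y$ and a different $T_1$. Let $X(\omega)$ be the set of first entries of the triples in the fibre of $S$ through $\omega''$. It has $R^{\dim(x\mid S)+o(1)}$ elements.

Let $\omega'$ be a triple in that fibre. By \eqref{E:sep} and (S1),
\[
|v-v''|\gtrsim\Lambda\ell_2'',\qquad |v'-v''|\lesssim\ell_2'',
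\]
so $|v-v'|\gtrsim\Lambda\ell_2''$. Since $\omega$ and $\omega''$ have the same $y$, we have $h''\sim h$ and
\[
(\xi-\xi')+(v-v')\tau=\Delta(\omega',\omega)=\Delta(\omega',\omega'')+O(\eta)=O(h\ell_2'').
\]
It follows that
\[
\tau=-\frac{\xi_x-\xi_{x'}}{v_x-v_{x'}}+O(\ell_{J-6}).
\]
The fraction depends only on $x$ and $x'$. By \eqref{E:sep}, the sets $X(\omega)$ belonging to different values of $T_{J-7}$ are therefore disjoint. Thus $\dim x\ge\dim(T_{J-7}\mid x)+\dim(x\mid S)$. Using (S3), we obtain
\begin{equation}\label{E:tubes}
\dim S=\dim x-\dim(x\mid S)+\dim(S\mid x)\ge2\dim(T_{J-7}\mid x)\ge2J-15.
\end{equation}

\emph{Step 4: the number of cells in a tube.}
Fix $(y,S)$, and choose one triple $\omega$ in this fibre for each possible value of $T_{J-3}$. By (C1) and (S2),
\[
\dim(T_{J-1}\mid x,S,T_{J-2})=\dim(T_{J-1}\mid x,T_{J-2})\ge\tfrac12.
\]
So we may choose $\omega''$ with the same $(x,S,T_{J-2})$ as $\omega$ and a different $T_{J-1}$. Let $Y(\omega)$ be the set of last entries of the triples in the fibre of $(S,Q_J)$ through $\omega''$. It has $R^{\dim(y\mid S,Q_J)+o(1)}$ elements.

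For $\omega'$ in that fibre, we have $|\tau-\tau''|\gtrsim\Lambda\ell_J''$ and $|\tau'-\tau''|\lesssim\ell_J''$. Hence $|\tau-\tau'|\gtrsim\Lambda\ell_J''$. Since $\omega$ and $\omega''$ have the same $x$,
\[
(\zeta'-\zeta)-v(\tau'-\tau)=\Delta(\omega,\omega')=\Delta(\omega'',\omega')+O(\eta)=O((\ell_J'')^2).
\]
As $\ell_J''\le\ell_{J-2}$, it follows that
\[
v=\frac{\zeta_{y'}-\zeta_y}{\tau_{y'}-\tau_y}+O(\ell_{J-2}).
\]
By \eqref{E:sep}, the sets $Y(\omega)$ belonging to different values of $T_{J-3}$ are disjoint. Thus $\dim(y\mid S)\ge\dim(T_{J-3}\mid y,S)+\dim(y\mid S,Q_J)$, and
\begin{align*}
\dim(Q_J\mid S)&=\dim(y\mid S)-\dim(y\mid S,Q_J)+\dim(Q_J\mid y,S)\\
&\ge2\dim(T_{J-3}\mid y,S)\ge2\dim(T_{J-3}\mid y,T_2)\ge2J-11.
\end{align*}
The second inequality uses (S2). Since $Q_J$ determines $S$, adding \eqref{E:tubes} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:lac}]
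Apply \eqref{E:rescale} with $\lambda=1$, and write $\lambda_i=\ell_{ic}$. Then $\lambda_1\le1/\Lambda$ and $\lambda_{i+1}\le\lambda_i^{10}$. For $2\le i\le82$, put
\[
\eta_i=\lambda_i/\lambda_{i-1}\le\lambda_i^{9/10},\qquad W_i=\lfloor w_x/\eta_i\rfloor.
\]
By Lemma~\ref{L:curv} with $j=(i-1)c-2$,
\begin{equation}\label{E:W}
\dim(W_i\mid Q_{ic})\le4(c+2)\le5c.
\end{equation}

Give parabolas the norm $\|P\|=\sup_{[0,1]}|P|$. For every $t\in[0,1]$, it is comparable to $|P(t)|+|\dot P(t)|+|\ddot P|$. Let $X$ be the set of first entries of the present $\Omega$, and let $\mathcal B(x,\rho)$ be the set of elements of $X$ within distance $\rho$ of $x$. By pigeonholing, there are constants $\nu_i\le\dim x$ such that every triple satisfies
\[
|\mathcal B(x,\lambda_i^{1/2})|=R^{\nu_i+o(1)}.
\]
By (C2), two triples with the same $(Q_{ic},W_i)$ have $\|x-x'\|\lesssim\lambda_i^{9/10}$. Hence $\nu_i\ge\dim(x\mid Q_{ic},W_i)$. With \eqref{E:W}, this gives
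\begin{equation}\label{E:room}
\nu_2-\nu_{82}\le\dim(Q_{82c},W_{82})\le333c.
\end{equation}
We claim that
\begin{equation}\label{E:jump}
\nu_i-\nu_{i+8}\ge(i-1)c-1,\qquad 2\le i\le74.
\end{equation}
The right side is at least $(i-2)c$. Summing over $i=2,10,\dots,74$ gives $\nu_2-\nu_{82}\ge360c$, contrary to \eqref{E:room}. It remains to prove the claim.

By (C1) and \eqref{E:W},
\[
\dim(T_{(i+6)c}\mid y,T_{ic},W_i)\ge6c-5c>0.
\]
So each $\omega$ has a partner $\omega'$ with the same $(y,T_{ic},W_i)$ and a different $T_{(i+6)c}$. We have $\lambda_{i+7}'\le|t-t'|\le\lambda_i$. Since $x$ and $x'$ are both tangent to $y$, the difference $P=x'-x$ is
\[
P(s)=\tfrac12(w_{x'}-w_y)(s-t')^2-\tfrac12(w_x-w_y)(s-t)^2.
\]
Thus $|P(t)|\sim|t-t'|^2$, $|\dot P(t)|\sim|t-t'|$ and $|\ddot P|\le\eta_i$. Consequently
\[
|t-t'|\lesssim\|P\|\lesssim\lambda_i^{9/10},\qquad |P(t)|\lesssim\lambda_i\|P\|.
\]

Let $\mathcal B_\omega=\mathcal B(x',(\lambda_{i+8}')^{1/2})$. Its radius is at most $(\lambda_{i+7}')^5\le\lambda_i|t-t'|\lesssim\lambda_i\|P\|$. Hence every $x^*\in\mathcal B_\omega$ satisfies
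\begin{equation}\label{E:nearroot}
0<\|x^*-x\|\le\lambda_i^{1/2},\qquad |(x^*-x)(t)|\lesssim\lambda_i\|x^*-x\|.
\end{equation}
If all complex roots of a parabola $P^*$ are at distance at least $\rho$ from $t\in[0,1]$, where $\rho\le1$, then factoring gives $\|P^*\|\le4\rho^{-2}|P^*(t)|$. By \eqref{E:nearroot}, therefore, $x^*-x$ has a root within $O(\lambda_i^{1/2})$ of $t$. Since $\lambda_i^{1/2}\le\lambda_{i-1}$, condition \eqref{E:whit} shows that $T_{(i-1)c-1}$ contains the real part of this root.

Now fix $x$, and choose one triple $\omega$ containing it for each of the $R^{(i-1)c-1+o(1)}$ possible values of $T_{(i-1)c-1}$. These intervals are disjoint, so no $x^*$ belongs to more than two of the sets $\mathcal B_\omega$. Each $\mathcal B_\omega$ has $R^{\nu_{i+8}+o(1)}$ elements. Order the chosen triples by the value of $\lambda_i$. By \eqref{E:nearroot}, all the sets $\mathcal B_\omega$ lie in the ball $\mathcal B(x,\lambda_i^{1/2})$ belonging to the largest value, and this ball has $R^{\nu_i+o(1)}$ elements. This proves \eqref{E:jump}.
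\end{proof}

\section{Construction of the ordered system and remaining proofs}\label{S:constr}

We still owe the proofs of Proposition~\ref{P:constr}, Lemma~\ref{L:reg} and Corollary~\ref{C:circles}. We begin with the proposition, for which we return to the minimal counterexample $U$. In the next two lemmas the unit is $N$.

\begin{lemma}\label{L:mix}
If a variable $f$ on a large subset of $U$ is determined by $p$ and is also determined by $x$, then $\dim f=0$.
\end{lemma}

\begin{proof}
Let $\theta=N^{-\dim f}$. A fibre of $f$ contains at least $N^{-o(1)}\theta I$ incidences. It involves at most $N^{o(1)}\theta m$ jets and $N^{o(1)}\theta n$ parabolas. Since $\Phi(\theta m,\theta n)\le\theta\Phi(m,n)$, the choice of the configuration gives $\theta\le N^{o(1)}\theta^{1+\eps}$. Hence $\dim f=0$.
\end{proof}

\begin{lemma}\label{L:frame}
Let $w_0\in\R$, and let $U'\subset U$ be a large set on which $w_x\ne w_0$. Then $\sigma=\lfloor\log_2|w_x-w_0|\rfloor$ is constant on a large subset of $U'$.
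\end{lemma}

\begin{proof}
It suffices to show that $\dim\sigma=0$. Since $\sigma$ is a function of $x$, Lemma~\ref{L:mix} reduces this to $\dim(\sigma\mid p)=0$. Suppose that $\dim(\sigma\mid p)=3\delta>0$.

Let $f_1(p)=t$ and $f_2(p)=v-w_0t$. Along a parabola $x$, the function $f_2$ is affine in $f_1$ with slope $w_x-w_0$. For $i=1,2$, order the jets by $f_i$, breaking ties arbitrarily, and cut them into $\lceil N^\delta\rceil$ runs of nearly equal size. Let $g_i(p)$ be the index of the run containing $p$, and let $Z_i$ be the set of values of $f_i$ at the first members of the runs.

Discard every incidence for which $|w_x-w_0|$ is within a factor $2$ of some ratio
\[
|f_2(p)-z_2|\,/\,|f_1(p)-z_1|,\qquad z_1\in Z_1,\ z_2\in Z_2.
\]
For each $p$ this removes $O(N^{2\delta})$ values of $\sigma$, so a large set remains. On it $\dim g_i>0$, and hence $\dim(g_i\mid x)>0$ by Lemma~\ref{L:mix}.

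We can therefore find remaining incidences $(p_1,x)$, $(p_2,x)$, $(p_3,x)$ with distinct values of $g_1$ and distinct values of $g_2$. Label them in monotone order of $t$, in the direction that makes $|t_1-t_2|\ge|t_2-t_3|$. Some $z_i\in Z_i$ lies weakly between $f_i(p_2)$ and $f_i(p_3)$, and then
\[
1\le\frac{|f_i(p_1)-z_i|}{|f_i(p_1)-f_i(p_2)|}\le2,\qquad i=1,2.
\]
Thus $(p_1,x)$ was discarded, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:constr}]
\emph{Step 1: the intervals.}
List the distinct values of $t$ in increasing order. For $0\le i\le\lceil\log_2N\rceil$, cut the list into consecutive runs of length $2^i$, the last of which may be shorter. For an incidence $(p,x)$, let $n_i$ be the number of incidences of $x$ in the run of length $2^i$ containing $t$. Thus $n_0=1$, and the last $n_i$ equals $R^{M+1+o(1)}$.

For each $i$, the incidences with $n_i<n_{i+1}/\Lambda^2$ form a proportion at most $2/\Lambda^2$ of $U$. We discard all of them. For $1\le k\le M$, let $i_k$ be the least $i$ with $n_i\ge R^{M+1-k}$. Then $n_{i_k}=R^{M+1-k+o(1)}$, and we may assume that the $i_k$ are constant.

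Let $T_k$ be the convex hull of the run of length $2^{i_k}$ containing $t$, and let $T_0$ be the convex hull of the whole list. These intervals are nested and have positive length. The pair $(x,T_k)$ takes at most $|U|R^{-(M+1-k)+o(1)}$ values, and its fibres have at most $R^{M+1-k+o(1)}$ elements. Hence $\dim(T_k\mid x)=k$.

Let $\Omega_0$ be the set of all triples $(x,p,y)$ with $(p,x)$ and $(p,y)$ in the resulting regular set $U$. Both projections from $\Omega_0$ to $U$ have fibres of size $R^{\dim(x\mid p)+o(1)}$, so both preserve all these dimensions. In particular $\dim(T_k\mid x)=\dim(T_k\mid y)=k$. It remains to find a large subset of $\Omega_0$ on which \eqref{E:trans} and \eqref{E:whit} hold.

\emph{Step 2: the curvatures.}
The parabolas through a jet $p$ have distinct curvatures. Order these, and let $K(p)$ be the closed interval spanned by the middle half. We claim that some $w_0$ belongs to $K(p)$ for a proportion $N^{-o(1)}$ of the jets.

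Otherwise there is $\delta>0$ such that every real number belongs to $K(p)$ for a proportion at most $N^{-\delta}$. Order the jets by the left endpoint of $K(p)$ and cut them into $\lceil N^{\delta/2}\rceil$ runs of nearly equal size. Mark the left endpoint belonging to the first member of each run. For all but a proportion $o(1)$ of the jets, $K(p)$ lies in one component of the complement of the marks.

Consider the incidences with such a jet and with $w_x\in K(p)$. They form a large set, on which that component is a function of $p$ and also a function of $x$. It has positive dimension, since each component receives jets from only one run. This contradicts Lemma~\ref{L:mix} and proves the claim.

Apply Lemma~\ref{L:frame} to the incidences with $w_0\in K(p)$ and $w_x>w_0$. We obtain a large regular set $U^+$ on which $\sigma$ has a constant value $\sigma^+$. Apply the lemma again to the incidences of $U$ whose jet occurs in $U^+$ and for which $w_x<w_0$. This gives a large set $U^-$ and a constant $\sigma^-$.

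The triples with $(p,x)\in U^+$ and $(p,y)\in U^-$ form a large subset $\Omega$ of $\Omega_0$. Subtract $\frac12w_0s^2$ from every parabola, divide by $2^{1+\max\{\sigma^+,\sigma^-\}}$, and transform the jets accordingly. This leaves $t$ unchanged and yields \eqref{E:trans}.

\emph{Step 3: the separation.}
If \eqref{E:whit} does not hold on a large subset, we may assume that
\[
\dist(T_{k+1},c)<\Lambda\ell_{k+1}
\]
throughout $\Omega$, for a fixed $k$. Here $c$ is always the left, or always the right, endpoint of $T_k$. Put $j=\lfloor\log_2|t-c|\rfloor$, with $j=-\infty$ if $t=c$.

For given $T_k$ and finite $j$, the possible intervals $T_{k+1}$ are disjoint. They have length at least $2^j/(\Lambda+1)$ and come within $2^{j+1}$ of $c$, so there are $O(\Lambda)$ of them. If $j=-\infty$ there is only one. Thus $(T_k,j)$ determines $T_{k+1}$.

Given $c$, let $\mu(s,\rho)$ be the number of our $n$ parabolas whose derivative at $c$ is within $\rho$ of $s$. Call an integer $i$ \emph{critical} for $x$ if
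\[
\mu(\dot x(c),2^{i+3})\ge2\mu(\dot x(c),2^{i-3}).
\]
These counts lie between $1$ and $N$, so each $x$ has $O(\log N)$ critical integers. For a triple with finite $j$, condition \eqref{E:trans} gives
\[
|\dot x(c)-\dot y(c)|=|w_x-w_y|\,|t-c|\in[2^{j-1},2^{j+2}].
\]
The intervals of radius $2^{j-3}$ about $\dot x(c)$ and $\dot y(c)$ are therefore disjoint, and both lie within $2^{j+3}$ of either centre. So $j$ is critical for whichever of $x$ and $y$ has the smaller count.

On a large subset, then, one of $(x,T_k)$ and $(y,T_k)$ determines $j$, and hence determines $T_{k+1}$. This is impossible, because $\dim(T_{k+1}\mid x,T_k)=\dim(T_{k+1}\mid y,T_k)=1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:reg}]
Let $f_1,\dots,f_r$ be the tuples in question. By dyadic pigeonholing there are numbers $s_i$ and a subset $\Omega_1$ of density at least $\theta=(1+\log_2|\Omega|)^{-r}$ with the following property. Each fibre of $f_i$ in $\Omega$ that meets $\Omega_1$ has between $s_i$ and $2s_i$ elements. In particular, $f_i$ takes at most $|\Omega|/s_i$ values on $\Omega_1$.

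Repeatedly delete from $\Omega_1$ any fibre of any $f_i$ that has fewer than $\theta s_i/(2r)$ remaining elements. At most $\theta|\Omega|/2$ elements are deleted in all. What remains is large, and it is regular along a subsequence.

For the second assertion, the number of values of $f$ on a large subset $\Omega'$ is at most $|f(\Omega)|$. It is at least $|\Omega'|$ divided by the size of the largest fibre in $\Omega$, and this quotient is $N^{-o(1)}|f(\Omega)|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:circles}]
Represent the circle with centre $(a,b)$ and radius $r$ by the point $(a,b,r)$. A circle tangent to a directed point at $q$ lies on one of the two lines
\[
\{(q,0)+r(\mathbf n,1):r\in\R\},
\]
where $\mathbf n$ is a unit normal to the given direction. After a rotation, each of the normals that occur has the form $(1-t^2,2t)/(1+t^2)$. The linear isomorphism
\[
(a,b,r)\longmapsto\tfrac12\bigl[(r+a)s^2-2bs+(r-a)\bigr]
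\]
sends $(1-t^2,2t,1+t^2)$ to $(s-t)^2$. We obtain $n$ distinct parabolas and $2m$ distinct jets, and distinct tangencies give distinct incidences. Theorem~\ref{T:main} now gives the first assertion.

For the second, the number $m$ of directed points in question is at most $n^2$. The first assertion therefore gives
\[
km\le C_\eps n^{\eps/2}(m^{1/2}n^{2/3}+m+n).
\]
Since $k\ge n^\eps$, the middle term can be absorbed when $n$ is large. Solving for $m$ completes the proof.
\end{proof}

\end{document}
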